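\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calK}{\mathcal{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\sgn}{sgn}

\title[Skorokhod problem]{Uniqueness for the Skorokhod problem in an orthant:
supercritical cases}
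\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider Brownian motion in the non-negative orthant with oblique reflection,
\[X(t)=B(t)+RM(t),\]
where $R=I-Q$ has unit diagonal and $M$ is the vector of boundary local times.
Bass and Burdzy proved pathwise uniqueness when $R$ is completely-$\calS$ and
$|Q|$ has spectral radius at most 1. Our first result removes the spectral
condition from every irreducible block of $Q$ whose signs are balanced, and
allows the spectral radius of any other block that is not a cycle to go slightly
past 1. We also show that, under the hypothesis of Bass and Burdzy, uniqueness
holds for all continuous driving functions exactly when $R$ is invertible. Our
second result is a sharp threshold in dimension two. If the off-diagonal entries
of $R$ satisfy $a_1+a_2\ge0$, then pathwise uniqueness holds if and only if
$|a_1a_2|\le\exp(\frac\pi2(a_1+a_2))$.
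\end{abstract}

\maketitle

\section{Introduction}\label{sect-intro}

We study uniqueness for the Skorokhod problem in $D=[0,\infty)^d$, with a
constant direction of reflection on each face $D_i=\{x\in D:x_i=0\}$. Throughout,
$R$ is a $d\times d$ matrix with unit diagonal and $Q=I-R$. Absolute values,
positive parts and inequalities of vectors and matrices are understood entry by
entry, and $\rho$ denotes the spectral radius.

\begin{definition}\label{def-det}
Let $f:[0,\infty)\to\R^d$ be continuous with $f(0)\in D$. A solution of the
deterministic Skorokhod problem with driving function $f$ is a pair $(g,m)$ of
continuous $\R^d$-valued functions such that\\
(1) $g(t)=f(t)+Rm(t)\in D$ for all $t$;\\
(2) $m(0)=0$ and each $m_i$ is non-decreasing;\\
(3) the measure $dm_i$ is carried by $\{t:g_i(t)=0\}$.
\end{definition}

\begin{definition}\label{def-sto}
Let $B$ be a standard $d$-dimensional $\{\calF_t\}$-Brownian motion started at
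$x_0\in D$. A solution of the stochastic Skorokhod problem is an
$\{\calF_t\}$-adapted pair $(X,M)$ that almost surely solves the deterministic
problem with $f=B$. It is strong if it is adapted to the completed filtration of
$B$. Pathwise uniqueness holds for $R$ if, for every $x_0$, any two solutions
with the same filtration and the same $B$ are indistinguishable.
\end{definition}

For a set $J$ of indices, let $R_J$ be the corresponding principal submatrix.
The matrix $R$ is completely-$\calS$ if for each non-empty $J$ there is $x\ge0$
with $R_Jx>0$. Taylor and Williams \cite{TW} showed that a solution of the
stochastic problem then exists and is unique in law.

Pathwise uniqueness is less well understood. When $\rho(|Q|)<1$ it follows from
uniqueness for the deterministic problem \cite{HR,W95}. Other sufficient
conditions for deterministic uniqueness are in \cite{Ta,DI,DR}, and
counterexamples are in \cite{Man,BEK,BB1}. The work closest to ours is that of
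Bass and Burdzy, who proved pathwise uniqueness and strong existence when $R$ is
completely-$\calS$ and $\rho(|Q|)\le1$ \cite[Theorem 1.3]{BB1}.

Our first main result extends that theorem. Put two distinct indices in the same
\emph{class} if each can be reached from the other in the directed graph with
edges $\{(i,j):Q_{ij}\ne0\}$. Call a class $E$ \emph{balanced} if there are signs
$s_i\in\{-1,1\}$ with
\begin{equation}\label{balanced}
s_iQ_{ij}s_j\ge0,\qquad i,j\in E.
\end{equation}
Call $E$ a \emph{cycle} if each column of $Q_E$ has exactly one non-zero entry.

\begin{theorem}\label{main}
Suppose $R$ is completely-$\calS$ and $\rho(|Q_E|)\le1$ for every unbalanced
class $E$.

\noindent(i) Pathwise uniqueness holds for $R$, and there is a strong solution
from every starting point.

\noindent(ii) Suppose also that no unbalanced class with $\rho(|Q_E|)=1$ is a
cycle. Then there is $\eps>0$ such that the conclusions of (i) hold for every
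matrix $\wt R$ obtained by changing the off-diagonal entries of $R$ by less than
$\eps$, where a zero entry $R_{ij}$ may be changed only if $i$ and $j$ lie in the
same unbalanced class.
\end{theorem}

Since $\rho(|Q|)=\max_E\rho(|Q_E|)$, part (i) contains the theorem of Bass and
Burdzy. It allows $\rho(|Q|)$ to be arbitrarily large. For instance, it applies
to $R=\left(\begin{smallmatrix}I&A\\A'&I\end{smallmatrix}\right)$ for all
rectangular matrices $A,A'\ge0$. By part (ii), if $|Q|$ is irreducible,
$\rho(|Q|)=1$, and the single class is neither balanced nor a cycle, then
pathwise uniqueness holds in a full neighborhood of $R$. Both parts cover
matrices for which deterministic uniqueness fails; see Remark \ref{examples}.

In the range $\rho(|Q|)\le1$ itself we can also settle the deterministic problem.

\begin{theorem}\label{det}
Suppose $R$ is completely-$\calS$ and $\rho(|Q|)\le1$. The solution $(g,m)$ of
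the deterministic problem is unique for every driving function if and only if
$R$ is invertible. If $|Q|$ is irreducible, then $g$ is unique whether or not $R$
is invertible.
\end{theorem}

The critical case $d=2$ is due to Mandelbaum \cite{Man} (see \cite{Ba}) and to
\cite[Theorem 1.4]{BB1}.

The proof in \cite{BB1} rests on a fixed point theorem for non-expansive maps.
We use instead an inequality for the difference of two solutions, a monotone
iteration, and the fact that Brownian motion can visit the faces in any
prescribed order. From \cite{BB1} we take the decomposition into classes, the
use of $\rho(Q^+)<1$ for a priori bounds, and the appeal to uniqueness in law.
Differential inequalities for the difference of two solutions go back to
\cite{Man}. Monotonicity properties for $Q\ge0$ can be found in \cite{KW}.
Section \ref{sect-irred} treats a single class, and Section \ref{sect-general}
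proves Theorems \ref{main} and \ref{det}.

Our second main result concerns $d=2$ and consists of two theorems. Write
\[R=\begin{pmatrix}1&a_1\\a_2&1\end{pmatrix}.\]
The completely-$\calS$ matrices with $\rho(|Q|)>1$, that is, with $|a_1a_2|>1$,
fall into three cases:\\
(1) $a_1,a_2>0$;\\
(2) $a_1a_2<0$ and $a_1+a_2\ge0$;\\
(3) $a_1a_2<0$ and $a_1+a_2<0$.

In Case (3), Bass and Burdzy \cite{BB2} proved that pathwise uniqueness fails if
$\log|a_1a_2|>\frac\pi2|a_1+a_2|$. (Their $a_i$ have the opposite sign to ours.)
They note that their methods leave open Cases (1) and (2) and the rest of Case
(3). We settle Cases (1) and (2), including the borderline.

\begin{theorem}\label{threshold}
Suppose $d=2$ and $a_1+a_2\ge0$. Pathwise uniqueness holds if and only if
\begin{equation}\label{sharp}
|a_1a_2|\le\exp\Big(\frac\pi2(a_1+a_2)\Big).
\end{equation}
If \eqref{sharp} fails, there is no strong solution started at the origin.
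\end{theorem}

The next theorem shows that uniqueness also extends into Case (3). It follows
that the bound $\rho(|Q|)\le1$ is sharp at only two completely-$\calS$ matrices
in the plane.

\begin{theorem}\label{nbhd}
Suppose $d=2$, $R$ is completely-$\calS$, and $|a_1a_2|\le1$. Pathwise uniqueness
holds throughout some neighborhood of $(a_1,a_2)$ if and only if
$(a_1,a_2)\ne\pm(1,-1)$.
\end{theorem}

In particular, the hypothesis on cycles in Theorem \ref{main}(ii) cannot simply
be dropped. We do not find the exact threshold in Case (3), and we do not
estimate the size of the neighborhoods in Theorems \ref{main}(ii) and \ref{nbhd}.

Theorems \ref{threshold} and \ref{nbhd} are proved in Section \ref{sect-2d}. The
starting point is the observation in \cite{BB2} that a round trip between the
faces multiplies the distance between nearby solutions by $|a_1a_2|$. Round trips
were counted earlier, for perturbed reflected Brownian motion, by Chaumont and
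Doney \cite{CD}; see also \cite{Wa}. Condition \eqref{sharp} says that a Lyapunov
exponent is non-positive, and the dichotomy is analogous to one known for smooth
stochastic flows \cite{Bax}.

\section{The irreducible case}\label{sect-irred}

We write $\norm{x}=\max_i|x_i|$ and use the same symbol for the associated
operator norm. The standard basis is $e_1,\dots,e_d$, and $\one=\sum_ie_i$. The
letters $c,C$ denote positive constants that may change from line to line.

We use three standard facts.

\noindent(1) If $A\ge0$ is irreducible, there is $y>0$ with $y^TA=\rho(A)y^T$.
Moreover $\rho(A')<\rho(A)$ if $0\le A'\le A$ and $A'\ne A$, and hence also if
$A'$ is a proper principal submatrix of $A$. See \cite[Chapter 8]{HJ} and
\cite[Lemma 2.3]{BB1}.

\noindent(2) By Skorokhod's one-dimensional lemma, a continuous $m$ gives a
solution $(f+Rm,m)$ if and only if $m=\calT m$, where
\[\calT m(t)=\sup_{s\le t}\,(Qm(s)-f(s))^+.\]

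\noindent(3) If $u$ is continuous and locally of bounded variation, then
$1_{\{u=0\}}\,du=0$ and $d|u|=\sgn(u)\,du$.

The first two lemmas do not require irreducibility. For $s\le t$ let
$\omega(s,t)$ be the vector with entries $\sup_{s\le u\le t}(f_i(s)-f_i(u))$.

\begin{lemma}\label{apriori}
Suppose $\rho(Q^+)<1$ and let $G=(I-Q^+)^{-1}\ge0$. Then $R$ is
completely-$\calS$, and every solution satisfies
\begin{equation}\label{osc}
0\le m(t)-m(s)\le G\omega(s,t),\qquad s\le t.
\end{equation}
\end{lemma}

\begin{proof}
With $x=G\one$ we have $R_Jx_J\ge(x-Q^+x)_J>0$. If $m$ is non-decreasing and
$s\le u\le t$, then $Qm(u)-f(u)\le\calT m(s)+Q^+(m(t)-m(s))+\omega(s,t)$. Hence
\begin{equation}\label{T-incr}
0\le\calT m(t)-\calT m(s)\le Q^+(m(t)-m(s))+\omega(s,t).
\end{equation}
For $m=\calT m$, rearrange and multiply by $G$.
\end{proof}

\begin{lemma}\label{key}
Let $(g,m)$ and $(g',m')$ be solutions with the same driving function. Put
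$z=g-g'$ and $k=m-m'$, and let $v_i(s,t)$ be the total variation of $k_i$ on
$[s,t]$. Then
\[|z(t)|-|z(s)|\le(|Q|-I)\,v(s,t).\]
\end{lemma}

\begin{proof}
We have $dz_i=dk_i-\sum_jQ_{ij}\,dk_j$. On $\{z_i>0\}$ we have $g_i>0$, so
$dk_i=-dm_i'$. On $\{z_i<0\}$ we have $dk_i=dm_i$. Thus
$\sgn(z_i)\,dk_i=-|dk_i|$ on $\{z_i\ne0\}$, and on this set
\[d|z_i|+|dk_i|\le\sum_j|Q_{ij}|\,|dk_j|.\]
On $\{z_i=0\}$, fact (3) gives $d|z_i|=0$ and $dk_i=\sum_jQ_{ij}\,dk_j$, so the
inequality holds there too. Integrate it over $[s,t]$.
\end{proof}

For the rest of this section we assume that $\{1,\dots,d\}$ is a single class.
We apply the words ``balanced'' and ``cycle'' to $Q$ itself.

\begin{proposition}\label{critical}
Suppose $\rho(|Q|)\le1$. Then two solutions with the same driving function have
the same $g$. If $Q$ is unbalanced, then $R$ is invertible and $\rho(Q^+)<1$.
\end{proposition}

\begin{proof}
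Choose $y>0$ with $y^T|Q|\le y^T$. By Lemma \ref{key}, $y^T|z(t)|$ is
non-increasing. It starts at 0, so $z\equiv0$.

Suppose $Qx=x$ with $x\ne0$. Then $|x|\le|Q||x|$, and multiplying by $y^T$ shows
that equality holds. Irreducibility gives $|x|>0$. Equality in the triangle
inequality then gives $x_iQ_{ij}x_j\ge0$ for all $i,j$, so $Q$ is balanced.
Finally, an unbalanced $Q$ has a negative entry, so $\rho(Q^+)<\rho(|Q|)$ by
fact (1).
\end{proof}

When \eqref{balanced} holds, write $m\preceq m'$ if $s_im_i(t)\le s_im_i'(t)$ for
all $i$ and $t$.

\begin{proposition}\label{monotone}
Suppose $R$ is completely-$\calS$ and $Q$ is balanced. Then $\rho(Q^+)<1$. For
each $f$ there is a solution $(\ol g,\ol m)$ such that $m\preceq\ol m$ for every
solution $(g,m)$. If $f$ is an adapted process, so is $\ol m$.
\end{proposition}

\begin{proof}
The matrix $Q^+$ is block diagonal with blocks $Q_J\ge0$, where $J$ is
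$\{i:s_i=1\}$ or $\{i:s_i=-1\}$. If $J$ is non-empty, there is $x\ge0$ with
$Q_Jx<x$. Then $x>0$ and $\rho(Q_J)<1$. Hence $\rho(Q^+)<1$.

Let $\calK$ be the set of functions $m$ that vanish at 0 and satisfy
\eqref{osc}. It is equicontinuous on bounded intervals. By \eqref{T-incr} and
the identity $Q^+G+I=G$, the map $\calT$ sends $\calK$ into itself. By
\eqref{balanced}, $\calT$ preserves $\preceq$.

Let $m^0_i(t)=(G\omega(0,t))_i$ if $s_i=1$, and $m_i^0=0$ if $s_i=-1$. Since
$0\le\omega(0,t)-\omega(0,s)\le\omega(s,t)$, the function $m^0$ lies in $\calK$,
and it is the greatest element of $\calK$ for $\preceq$. So the iterates
$\calT^nm^0$ decrease for $\preceq$. By equicontinuity they converge locally
uniformly, and the limit $\ol m$ is a fixed point of $\calT$. Any solution has
$m\in\calK$, so $m=\calT^nm\preceq\calT^nm^0$ for all $n$. Each iterate is
adapted if $f$ is.
\end{proof}

Let $P_iz=z-z_iRe_i$. This is the projection onto $\{z_i=0\}$ along the $i$th
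direction of reflection.

\begin{lemma}\label{word}
Suppose $\rho(|Q|)=1$ and $Q$ is neither balanced nor a cycle. Let $y>0$ satisfy
$y^T|Q|=y^T$. Then there are indices $i_1,\dots,i_n$ such that
\[y^T|P_{i_n}\cdots P_{i_1}z|\le\tfrac14\,y^T|z|,\qquad z\in\R^d.\]
\end{lemma}

\begin{proof}
Conjugating by the diagonal matrix with entries $y_i$, we may assume $y=\one$.
The transpose $A_i=P_i^T$ replaces the $i$th coordinate of a vector $u$ by
$\sum_jQ_{ji}u_j$ and leaves the others alone. Since $\sum_j|Q_{ji}|=1$, we have
$\norm{A_i}\le1$. By duality it suffices to find a product of the $A_i$ of norm
at most $1/4$. The \emph{orbit} of $u$ will mean the set consisting of $u$ and
its images under all such products.

We claim that if $\norm u=1$, some vector in the orbit has norm less than 1.
Suppose not. If $v$ is in the orbit and $J=\{j:|v_j|<1\}$ is non-empty,
irreducibility gives $i\notin J$ and $j\in J$ with $Q_{ji}\ne0$. Applying $A_i$
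adds $i$ to $J$, and repeating this produces a vector of norm less than 1. So the
orbit lies in $\{-1,1\}^d$. Consequently, for all $v$ in the orbit,
\begin{equation}\label{agree}
(A_iv)_i=\sgn(Q_{ji})\,v_j\qquad\text{whenever }Q_{ji}\ne0.
\end{equation}

Call $j$ frozen if $v_j=u_j$ throughout the orbit. As $Q$ is not a cycle, some
column has two non-zero entries $Q_{ji}$ and $Q_{ki}$. By \eqref{agree}, $v_jv_k$
is constant on the orbit. Each $A_l$ changes at most one coordinate, so $j$ is
frozen. Next, if $i$ is any frozen index and $Q_{li}\ne0$, then \eqref{agree}
shows that $l$ is frozen and $u_lQ_{li}u_i>0$. By irreducibility all indices are
frozen and $Q$ is balanced. This contradiction proves the claim.

The closure of an orbit is compact and is mapped into itself by each $A_i$. By
the claim, an element of least norm in it must be 0. We can therefore choose
products $\Pi_1,\dots,\Pi_d$ successively so that
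$\norm{\Pi_k\cdots\Pi_1e_k}\le1/(4d)$. Then $\norm{\Pi_d\cdots\Pi_1}\le1/4$.
\end{proof}

\section{Pathwise uniqueness}\label{sect-general}

Order the classes so that $Q_{ij}=0$ whenever the class of $j$ comes after the
class of $i$. Let $E$ be a class and $F$ the union of the earlier ones. If
$(g,m)$ is a solution, its coordinates in $F$ solve the problem for $R_F$ and
$f_F$, and the same is true of $F\cup E$. Its coordinates in $E$ solve the
problem for $R_E$ with driving function
\begin{equation}\label{driver}
f_E+R_{EF}\,m_F,\qquad\text{where }R_{EF}=(R_{ij})_{i\in E,\,j\in F}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{det}]
If $R$ is invertible, so is each $R_E$. If two solutions agree on $F$, then by
\eqref{driver} and Proposition \ref{critical} they have the same $g_E$, and hence
the same $m_E$. Uniqueness follows by induction over the classes. If $Rx=0$ with
$x\ne0$, take $f(t)=-tRx^+=-tRx^-$. Then $(0,tx^+)$ and $(0,tx^-)$ are distinct
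solutions. The last assertion is part of Proposition \ref{critical}.
\end{proof}

For the stochastic problem we need two known results. Let $R$ be
completely-$\calS$ and fix $x_0\in D$.

\noindent(A) A solution exists on some filtered probability space, and the law
of $(B,X,M)$ is the same for all solutions \cite[Theorem 1.3]{TW}.

\noindent(B) Take $B$ together with two copies of $(X,M)$ that are conditionally
independent given $B$. Both copies are solutions with respect to the joint
filtration. If they coincide almost surely, the solution is strong. This is the
construction of Yamada and Watanabe; see \cite{Ku} for a general version.

If there is a strong solution, then by (A) every solution is the same function
of $B$. So pathwise uniqueness from $x_0$, strong existence from $x_0$, and
coincidence of the two copies in (B) are equivalent.

\begin{lemma}\label{upcross}
Let $U\ge0$ be a continuous adapted process with $U(0)=0$ whose total variation
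on each bounded interval is integrable. Suppose that for each $\lambda>0$ there
is $C$ with the following property. For all small $\delta>0$ and every stopping
time $T$, on $\{T<\infty,\,U(T)=\delta\}$,
\[\P(\text{after $T$, the process $U$ hits $\lambda$ before }0\mid\calF_T)
\le C\delta^2.\]
Then $U\equiv0$ almost surely.
\end{lemma}

\begin{proof}
The expected number of passages of $U$ from 0 to $\delta$ completed by time $t$
is at most $C_t/\delta$, where $C_t$ is the expected variation on $[0,t]$.
Applying the hypothesis at the end of each passage gives
$\P(\sup_{s\le t}U(s)\ge\lambda)\le CC_t\delta$. Let $\delta\to0$.
\end{proof}

Under the hypotheses of Theorem \ref{main}, Propositions \ref{critical} and
\ref{monotone} give $\rho(Q^+)=\max_E\rho(Q_E^+)<1$. Let $\wt R=I-\wt Q$ be as in
part (ii). For small $\eps$, the matrix $\wt Q$ has the same classes as $Q$, the
same ones are balanced, and $\rho(\wt Q^+)<1$. Thus Lemma \ref{apriori} applies
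to $\wt R$ and its principal submatrices, with bounds that do not depend on
$\wt R$.

\begin{proposition}\label{perturb}
In the setting of Theorem \ref{main}(ii), let $E$ be an unbalanced class with
$\rho(|Q_E|)=1$, and let $F$ be the union of the earlier classes. If $\eps$ is
small enough, then any two solutions $(X,M)$ and $(Y,L)$ for $\wt R$ and $B$ that
satisfy $M_F=L_F$ also satisfy $M_E=L_E$.
\end{proposition}

\begin{proof}
We work with the coordinates in $E$ and drop the subscript $E$. The two solutions
have the common driving function $f=B_E+\wt R_{EF}M_F$. Take $y$ and
$i_1,\dots,i_n$ from Lemma \ref{word}, and set
\[Z=X-Y,\qquad U=y^T|Z|,\qquad r=\norm X\vee\norm Y.\]
Constants below do not depend on $\eps$. By Lemma \ref{key},
\begin{equation}\label{slow}
U(t)-U(s)\le C\eps\,\norm{v(s,t)}.
\end{equation}
Let $\kappa\ge1$ bound $\norm{\wt R}$ and $\norm{(I-\wt Q^+)^{-1}}$, and let
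$\eta=1/(4\kappa^2)$.

\emph{Step 1.} We construct a continuous path $\phi$ on $[0,n+1]$, with
$\phi(0)=0$ and not depending on $\wt R$ or the solutions, with the following
property. If $r(0)=1$ and $\norm{f(t)-f(0)-\phi(t)}\le\eta$ for $t\le t_1$, where
$t_1\le n+1$, then
\begin{equation}\label{steer}
\sup_{t\le t_1}U(t)\le(1+C\eps)U(0),\qquad\text{and}\qquad
U(t_1)\le\tfrac12U(0)\ \text{ if }t_1=n+1.
\end{equation}
Here time 0 stands for an arbitrary time, so $X(0)$ and $Y(0)$ may differ, and
$M,L$ are counted from that time. All assertions in this step refer to times up
to $t_1$.

On $[0,1]$ let $\phi(t)=2t\one$. By Lemma \ref{apriori},
$\norm{M(t)}\le\kappa\eta$, so $\norm{X(t)-X(0)-2t\one}\le1/2$. The same holds
for $L$ and $Y$. In particular all coordinates of $X(1)$ and $Y(1)$ lie in
$[1,4]$. We claim that
\begin{equation}\label{var0}
\norm{v(0,t)}\le C\norm{Z(0)},\qquad t\le1.
\end{equation}
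If $\norm{Z(0)}\ge1/2$, this follows from the bounds on $M$ and $L$. Otherwise
there is $j$ with $X_j(0),Y_j(0)>1/2$. Neither solution then touches $D_j$, so
$v_j=0$. With $J=E\setminus\{j\}$, Lemma \ref{key} gives
$(I-|\wt Q_J|)v_J\le|Z_J(0)|$. Since $\rho(|Q_J|)<1$, the matrix $I-|\wt Q_J|$
has a bounded non-negative inverse for small $\eps$. This proves \eqref{var0}.

Now let $1\le k\le n$ and $i=i_k$. Suppose all coordinates of $X(k)$ and $Y(k)$
lie in $[1,\Lambda_k]$ for a constant $\Lambda_k$. On $[k,k+1]$ let $\phi$
consist of three linear pieces. The first raises every coordinate except the
$i$th by $1+\kappa(\Lambda_k+1)$. The second lowers the $i$th coordinate by
$\Lambda_k+1$, and the third raises it by $\Lambda_k+2$.

Increments of $f$ and $\phi$ differ by at most $1/2$, so no face is hit during
the first piece. Afterwards, as long as only $D_i$ has been hit, $M_i$ has grown
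by at most $\Lambda_k+1$, so the other coordinates of $X$ are at least 1. Hence
only $D_i$ is hit, and
\[X_i(t)=f_i(t)-f_i(k)+\max\big(X_i(k),\omega_i(k,t)\big).\]
The same is true of $Y$. As $\omega_i(k,k+1)>\Lambda_k$, we get
$X_i(k+1)=Y_i(k+1)\ge1$. The increment of $Z$ is a multiple of $\wt Re_i$, so
$Z(k+1)=\wt P_iZ(k)$, where $\wt P_iz=z-z_i\wt Re_i$. All coordinates at time
$k+1$ lie in $[1,\Lambda_{k+1}]$ for a constant $\Lambda_{k+1}$. Finally,
$v_j(k,t)=0$ for $j\ne i$, and Lemma \ref{key} gives $v_i(k,t)\le|Z_i(k)|$.

By \eqref{slow}, $U$ grows by a factor of at most $1+C\eps$ on each of the $n+1$
unit intervals. This is the first half of \eqref{steer}. The second half follows
for small $\eps$ from Lemma \ref{word}, because
$Z(n+1)=\wt P_{i_n}\cdots\wt P_{i_1}Z(1)$.

\emph{Step 2.} Let $T$ be a stopping time, and work on $\{T<\infty,\,U(T)>0\}$.
Put
\[w(t)=\frac{f(T+r(T)^2t)-f(T)}{r(T)},\qquad
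\tau=(n+1)\wedge\inf\{t:\norm{w(t)-\phi(t)}\ge\eta\},\]
and $T'=T+r(T)^2\tau$. The increments of $B$, rescaled in the same way, form a
Brownian motion independent of $\calF_T$. Suppose its coordinates in $E$ stay
within $\eta/2$ of $\phi$ and its coordinates in $F$ stay close enough to 0. Then
$\tau=n+1$, by Lemma \ref{apriori} applied to $\wt R_F$. So
$\P(\tau=n+1\mid\calF_T)\ge p$ for a constant $p>0$. By Step 1 and scaling, for
small $\eps$ we have $U\le2U(T)$ on $[T,T']$ and
\[\E[U(T')^2\mid\calF_T]\le\big((1-p)(1+C\eps)^2+p/4\big)U(T)^2\le U(T)^2.\]

Iterate to obtain $T=T_0\le T_1\le\cdots$, with $T_{k+1}=T_k$ if $U(T_k)=0$. We
claim that $U$ vanishes at $\lim T_k$ if this limit is finite. Otherwise $r(T_k)$
has a positive limit. Then the successive values of $\tau$, $w(\tau)$ and
$\phi(\tau)$ tend to 0, contrary to the definition of $\tau$.

Thus $U$ can hit $\lambda$ before 0 only if $\sup_kU(T_k)\ge\lambda/2$. By the
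maximal inequality for the supermartingale $U(T_k)^2$, this has conditional
probability at most $4U(T)^2/\lambda^2$. The variation of $U$ is integrable by
Lemma \ref{apriori}, so Lemma \ref{upcross} gives $Z\equiv0$. By Proposition
\ref{critical}, $\wt R_E$ is invertible for small $\eps$. Hence $M_E=L_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (A) and (B) it suffices to prove pathwise uniqueness. Let $(X,M)$ and $(Y,L)$
be two solutions. Arguing by induction over the classes, we assume $M_F=L_F$ and
prove $M_E=L_E$.

(i) If $E$ is unbalanced, apply Proposition \ref{critical} with the driving
function \eqref{driver}. If $E$ is balanced, let $\ol M_E$ be the adapted process
given by Proposition \ref{monotone} for this driving function. Both $(M_F,M_E)$
and $(M_F,\ol M_E)$ give solutions for the completely-$\calS$ matrix
$R_{F\cup E}$ and the Brownian motion $B_{F\cup E}$. By (A) they have the same
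law. But $s_iM_i(t)\le s_i\ol M_i(t)$ for $i\in E$, and ordered random variables
with the same law are almost surely equal. By continuity $M_E=\ol M_E$. In the
same way $L_E=\ol M_E$.

(ii) For small $\eps$, the argument in (i) applies to $\wt R$ if $E$ is balanced
or $\rho(|Q_E|)<1$. Proposition \ref{perturb} covers the other classes.
\end{proof}

\begin{remark}\label{examples}
Part (i) applies when $d=2$, $a_1,a_2>0$ and $a_1a_2>1$, although deterministic
uniqueness then fails \cite[Theorem 1.5]{BB1}. For part (ii), let
\[Q=\lambda\begin{pmatrix}0&1/2&1/2\\-1&0&0\\-1&0&0\end{pmatrix},
\qquad\text{so that }\rho(|Q|)=\lambda.\]
The single class is neither balanced nor a cycle, so pathwise uniqueness holds
for $\lambda$ slightly larger than 1. On the other hand, duplicating the second
coordinate turns any solution of the planar problem with
$(a_1,a_2)=(-\lambda,\lambda)$ into a solution for this matrix. By Theorem
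\ref{threshold}, deterministic uniqueness therefore fails for every $\lambda>1$.
\end{remark}

\section{The two dimensional case}\label{sect-2d}

If $a_1a_2\ge0$, every class is balanced and Theorem \ref{main} applies whenever
$R$ is completely-$\calS$. So, after exchanging the coordinates if necessary, we
assume
\[R=\begin{pmatrix}1&-a\\b&1\end{pmatrix},\quad a,b>0,\qquad\text{and set}\quad
\beta=ab,\quad\mu=\frac\pi2(b-a).\]
Then $Q^+$ is nilpotent and Lemma \ref{apriori} applies. The constants in Lemmas
\ref{half}--\ref{turn} are uniform for $(a,b)$ in compact subsets of
$(0,\infty)^2$.

Let $W$ be a planar $\{\calF_t\}$-Brownian motion started at 0. A \emph{pair}
consists of two solutions
\[X=X(0)+W+RM,\qquad Y=Y(0)+W+RL,\]
whose starting points may differ. As before, $Z=X-Y$ and $r=\norm X\vee\norm Y$.
A pair restarted at a stopping time $T$ and rescaled by an $\calF_T$-measurable
factor is again a pair, so the estimates below also hold conditionally at
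stopping times. Note that $X_2\ge W_2$, so $r$ is unbounded.

We write $(\varrho,\theta)$ for polar coordinates. We will use the fact that the
probability that one coordinate of $W$ hits $-y$ before the other hits $-x$ is
\begin{equation}\label{race}
\tfrac2\pi\arctan(x/y)\le x/y,\qquad x,y>0.
\end{equation}

Let $X(0)\ne0$. The \emph{tour} of $X$ is its path until it first hits $D_2$ and
then until it next hits $D_1$. On each of these two legs only one face acts, so
Skorokhod's formula expresses the tour as a function of $X(0)$ and $W$. Let
$(0,\xi)$ be the endpoint of a tour started at $(0,1)$.

\begin{lemma}\label{half}
Let $\norm{X(0)}=1$, and let $T$ be the hitting time of one of the faces or the
end of the tour. Then
\begin{equation}\label{moments}
\E\Big[\sup_{t\le T}\norm{X(t)}^c+\sup_{t\le T}\norm{X(t)}^{-c}+T^c\Big]\le C.
\end{equation}
For $s$ near 0,
\begin{equation}\label{mellin}
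\E\,\xi^s=\Big(\cos\frac{\pi s}2-b\sin\frac{\pi s}2\Big)^{-1}
\Big(\cos\frac{\pi s}2+a\sin\frac{\pi s}2\Big)^{-1}.
\end{equation}
In particular $\xi$ is not constant and $\E\log\xi=\mu$.
\end{lemma}

\begin{proof}
We use harmonic functions of the type introduced in \cite{VW}. With
$\psi=\pi/2-\theta$, let
\[h_1=\varrho^s(\cos s\psi-b\sin s\psi),\qquad
h_2=\varrho^s(\cos s\theta+a\sin s\theta).\]
The derivative of $h_i$ in the direction $Re_i$ vanishes on
$D_i\setminus\{0\}$. So $h_i(X)$ is a local martingale until the hitting time $T$
of the other face. There is $s_0>0$ such that
$\varrho^s/2\le h_i\le2\varrho^s$ for $|s|\le s_0$. Taking $s=\pm s_0$, we see
that $\norm X$ leaves $[1/\lambda,\lambda]$ by time $T$ with probability at most
$C\lambda^{-s_0}$. Since $X_2\ge W_2$,
\[\P(T>t)\le Ct^{-s_0/4}+\P\Big(\sup_{u\le t}W_2(u)\le t^{1/4}\Big)\le Ct^{-c}.\]
This proves \eqref{moments} for one leg. Conditioning at the end of the first leg
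gives it for a tour. For $|s|<s_0$ the stopped local martingales have integrable
suprema, and optional stopping on each leg gives \eqref{mellin}.
\end{proof}

Let $\sigma$ and $\tau$ be the ends of the two legs of the tour. For $z\ge0$ put
\[\sigma'=\inf\{t\ge0:X_2(t)\le z\},\qquad
\tau'=\inf\{t\ge\sigma:X_1(t)\le az\}.\]
Call the tour \emph{$z$-clean} if $X_1>az$ on $[\sigma',\sigma]$ and $X_2>z$ on
$[\tau',\tau]$. A $z$-clean tour is also clean for all smaller values of $z$, and
it satisfies $\norm X\ge(1\wedge a)z$ throughout.

\begin{lemma}\label{clean}
(i) The probability that the tour is not $z$-clean is at most
$C(z/\norm{X(0)})^c$.

\noindent(ii) Suppose $Z(0)=(0,z)$ and the tour of $X$ is $z$-clean. Then
$\norm Z\le\max(1,a,\beta)z$ on $[0,\tau]$, and $Z(\tau)=(0,-\beta z)$. If $z>0$,
then $\sigma$ is the first zero of $Z_2$ and $\tau$ is the next zero of $Z_1$.
\end{lemma}

\begin{proof}
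(i) We may assume that $\norm{X(0)}=1$ and $z$ is small. By \eqref{moments},
outside an event of probability $Cz^c$ we have $\norm X\ge\sqrt z$ on the tour,
and then $X_1(\sigma')\ge\sqrt z$ and $X_2(\tau')\ge\sqrt z$. By \eqref{race},
the probability that $X_1(\sigma')\ge\sqrt z$ and the first condition fails is at
most $z/(\sqrt z-az)$. The probability that $X_2(\tau')\ge\sqrt z$ and the second
fails is at most $az/(\sqrt z-z)$.

(ii) On $[0,\sigma']$ we have $Y=X-(0,z)$. On $[\sigma',\sigma]$, as long as $Y$
has not returned to $D_1$, we have $L_2(t)=z-\min_{[\sigma',t]}X_2$ and
$Z=(aL_2,z-L_2)$. Then $Y_1\ge X_1-az>0$, so these formulas hold up to $\sigma$.
On $[\sigma,\tau']$ we have $Y=X-(az,0)$. On $[\tau',\tau]$ we find in the same
way that $Z=(az-\ell,-b\ell)$, where $\ell(t)=az-\min_{[\tau',t]}X_1$; here
$Y_2\ge X_2>0$.
\end{proof}

We also need to control $Z$ when the tour is not clean.

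\begin{lemma}\label{quarter}
(i) Suppose $Z_1(0)\ge0$ and $Z_2(0)>0$. Then $Z_2$ vanishes no later than $X$
hits $D_2$. Until the first zero of $Z_2$, we have $Z_1\ge0$, the process
$K=L_1-M_1$ is non-decreasing, and
\[Z_1=Z_1(0)+aL_2-K,\qquad Z_2=Z_2(0)-L_2-bK.\]
(ii) Suppose $Z_1(0)>0$ and $Z_2(0)\le0$. Then $Z_1$ vanishes no later than $X$
hits $D_1$. Until the first zero of $Z_1$, we have $Z_2\le0$, the process
$K=M_2-L_2$ is non-decreasing, and
\[-Z_2=-Z_2(0)+bL_1-K,\qquad Z_1=Z_1(0)-L_1-aK.\]
In both cases $\norm Z\le C\norm{Z(0)}$ on the interval in question.
\end{lemma}

\begin{proof}
(i) While $Z_2>0$ we have $X_2>0$, so $M_2=0$. This gives the two formulas. On
$\{Z_1<0\}$ we have $dL_1=0$ and so $dZ_1\ge0$; therefore $Z_1\ge0$. On
$\{Z_1>0\}$ we have $dK=dL_1$, and on $\{Z_1=0\}$ we have $dK=a\,dL_2$ by fact
(3). So $K$ is non-decreasing. It follows that $Z_2\le Z_2(0)$, $L_2\le Z_2(0)$
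and $Z_1\le Z_1(0)+aZ_2(0)$.

(ii) Now $M_1=0$. On $\{Z_2>0\}$ we have $dM_2=0$ and so $dZ_2\le0$; therefore
$Z_2\le0$. We have $dK=dM_2$ on $\{Z_2<0\}$ and $dK=b\,dL_1$ on $\{Z_2=0\}$. The
rest is as in (i).
\end{proof}

The next lemma will show that $Z$ is unlikely to become very small during one of
these intervals.

\begin{lemma}\label{porous}
Let $\{i,j\}=\{1,2\}$. For every pair and all $\ell,\delta>0$,
\[\P\big(X_j(t)\wedge Y_j(t)=0\text{ and }|L_i(t)-\ell|\le\delta\ell
\text{ for some }t\big)\le C\delta^c.\]
\end{lemma}

\begin{proof}
For $k\ge1$ let $\ell_k=4^{-k}\ell$, and let $T_k$ be the first time that
$L_i=\ell-\ell_k$. On $\{T_k<\infty\}$ we have $Y_i(T_k)=0$, and we put
$U_k=(X_j\wedge Y_j)(T_k)/\ell_k$. On $\{T_k=\infty\}$ put $U_k=\infty$. We make
two estimates conditionally on $\calF_{T_k}$. In proving them we restart at $T_k$
and rescale so that $\ell_k=1$.

(a) \emph{With probability at least $1-C_1/U_k$, the process $X_j\wedge Y_j$
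stays above $U_k\ell_k/2$ from time $T_k$ for as long as $L_i\le\ell+\ell_k$.}
Indeed, up to the first time $t$ at which $X_j\wedge Y_j=U_k/2$, neither solution
has touched $D_j$. So $M_i(t)\le L_i(t)=\sup_{u\le t}(-W_i(u))$. If
$L_i(t)\le2$, then $W_i$ has not hit $-3$, while $W_j(t)\le-U_k/2+2(a\vee b)$.
Now use \eqref{race}.

(b) \emph{For each $A>0$ there is $p>0$ such that $U_{k+1}\ge4A$ with probability
at least $p$.} For small $\eta$ and large $A'$, consider the event that
\[|W_i|\le\eta,\ W_j\ge-\eta\ \text{ on }[0,1],\qquad
W_i\ge-3,\ W_j\ge A'\ \text{ on }[1,2],\qquad W_i(2)\le-2.\]
It has positive probability. On it, Lemma \ref{apriori} gives
$\norm{L(1)}\le C\eta<3/4$ and $\norm{M(2)},\norm{L(2)}\le C$, with $C$
independent of $A'$. So $X_j\wedge Y_j\ge A$ on $[1,2]$ if $A'$ is large. Then
$L_j(2)\le C\eta$, and $Y_i(2)\ge0$ forces $L_i(2)\ge2-C\eta>3/4$. Hence
$T_{k+1}\in[1,2]$ and $U_{k+1}\ge4A$.

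Take $A=10C_1$ and $\Phi_k=1\wedge(A/U_k)^{1/2}$. If $U_k>A$, then (a) gives
$\E[\Phi_{k+1}\mid\calF_{T_k}]\le(2^{-1/2}+\frac1{10})\Phi_k$. If $U_k\le A$,
then (b) gives the bound $(1-p/2)\Phi_k$. So $\E\Phi_k\le Ce^{-ck}$. By (a), the
probability in the lemma is at most $\E\Phi_k$ when $\delta\le4^{-k}$.
\end{proof}

Suppose $Z(0)=(0,z)$ with $z>0$. Let $\sigma_*$ be the first zero of $Z_2$, and
let $\tau_*$ be the first zero of $Z_1$ from time $\sigma_*$ on. We call
$[0,\tau_*]$ a \emph{turn}. By Lemma \ref{quarter},
\[Z(\sigma_*)=(w,0),\quad 0\le w\le az,\qquad
Z(\tau_*)=(0,-z'),\quad0\le z'\le bw\le\beta z.\]
Let $r^*=\sup_{t\le\tau_*}r(t)$. Given a constant $\Lambda\ge1$, define $\wh r$
at zeros of $Z_1$ by $\wh r=r$ if $X$ and $Y$ are on $D_1$, and $\wh r=\Lambda r$
otherwise.

\begin{lemma}\label{turn}
(i) Almost surely $z'>0$ and $Y$ visits both faces during the turn. Moreover
\[\E\big[(z/z')^c+(r^*/r(0))^c+(\tau_*/r(0)^2)^c\big]\le C.\]
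(ii) For each small $s>0$ there are $\Lambda,C,c$, depending on $s$, such that
\[\E\Big[\Big(\frac{\wh r(\tau_*)}{\wh r(0)}\Big)^s\Big(\frac z{z'}\Big)^p\Big]
\le\beta^{-p}\,\E\,\xi^s+C\Big(\frac z{r(0)}\Big)^c,\qquad0\le p\le s.\]
\end{lemma}

\begin{proof}
(i) By Lemma \ref{quarter}(i), $Z_2-bZ_1=z-(1+\beta)L_2$ on $[0,\sigma_*]$, so
\begin{equation}\label{level}
L_2(\sigma_*)=\frac{z+bw}{1+\beta}.
\end{equation}
Let $t_0$ be the last zero of $X_1\wedge Y_1$ in $[0,\sigma_*]$, or 0 if there is
none. The process $K$ is constant on $[t_0,\sigma_*]$, so
$w\ge a(L_2(\sigma_*)-L_2(t_0))$. Put $\ell=z/(1+\beta)$. If $w\le\delta z$, it
follows that $|L_2(t_0)-\ell|\le C\delta\ell$. For small $\delta$ this forces
$t_0>0$, so $t_0$ is a zero of $X_1\wedge Y_1$. Lemma \ref{porous} now gives
$\P(w\le\delta z)\le C\delta^c$.

Restart at $\sigma_*$ and repeat the argument using Lemma \ref{quarter}(ii), with
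$(-Z_2,Z_1,L_1,b,a)$ in place of $(Z_1,Z_2,L_2,a,b)$ and $X_2\wedge Y_2$ in place
of $X_1\wedge Y_1$. This gives
$\P(z'\le\delta w\mid\calF_{\sigma_*})\le C\delta^c$, and the bound for $z/z'$
follows. By \eqref{level} and its analogue, $L_2$ and $L_1$ both increase during
the turn. The other two bounds follow from \eqref{moments}, applied to $X$ at
times 0 and $\sigma_*$, together with Lemma \ref{quarter} and
$z\le r(0)=\norm{X(0)}$.

(ii) Take $r(0)=1$, and let $(0,H)$ be the endpoint of the tour of $X$. If the
tour is $z$-clean, Lemma \ref{clean}(ii) gives $z'=\beta z$ and
$\wh r(\tau_*)^s=(H+\beta z)^s\le H^s+(\beta z)^s$. If $X(0)\in D_1$, then
$\E H^s=\E\,\xi^s$. In any case $\E H^s\le C$, and we choose $\Lambda$ with
$C\le\Lambda^s\E\,\xi^s$. So clean tours contribute at most
$\beta^{-p}\E\,\xi^s+Cz^s$. The others contribute at most $Cz^c$, by H\"older's
inequality, part (i), and Lemma \ref{clean}(i).
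\end{proof}

At the end of a turn we may exchange the names of $X$ and $Y$ and begin another.
We write $0=\tau_0<\tau_1<\cdots$ for the ends of successive turns, and
$z_n,r_n,\wh r_n$ for the values of $\norm Z,r,\wh r$ at $\tau_n$. If $\tau_n$
has a finite limit, both solutions are at the origin at that time, because each
visits both faces in every second turn.

To reach the case of equality in \eqref{sharp} we need a fact about random walks.

\begin{lemma}\label{walk}
Let $(\Delta_n,\Theta_n)$, $n\ge1$, be i.i.d. Suppose $\E\Delta_1=0$,
$\P(\Delta_1\ne0)>0$, $|\Delta_1|\le\Theta_1$, and $\E e^{3\gamma\Theta_1}<\infty$
for some $\gamma>0$. Let $V_n=v+\Delta_1+\dots+\Delta_n$ and
$\nu=\inf\{n\ge1:\Theta_n\ge V_{n-1}\}$. Then $\E\nu=\infty$ for all large $v$.
\end{lemma}

\begin{proof}
Let $h(x)=x+e^{-\gamma x}$. Then $\E h(x+\Delta_1)=h(x)+ce^{-\gamma x}$, where
$c=\E e^{-\gamma\Delta_1}-1>0$. For $x\ge0$, on $\{\Theta_1\ge x\}$ we have
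$h(x+\Delta_1)\le Ce^{\gamma\Theta_1}\le Ce^{3\gamma\Theta_1-2\gamma x}$. So
there is $x_1>0$ such that
\[\E[h(x+\Delta_1);\Theta_1<x]\ge h(x),\qquad x\ge x_1.\]
Note that $V_n>0$ for $n<\nu$. Thus $h(V_n)1_{\{n<\nu\}}$, stopped when $V_n<x_1$
or $n=\nu$, is a non-negative submartingale. It is bounded by
$1+v+\sum_{k\le\nu}|\Delta_k|$. If $\E\nu<\infty$, this bound is integrable by
Wald's identity, and the final value is at most $x_1+1$. Hence
$v\le h(v)\le x_1+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
If $a_1,a_2\ge0$, then \eqref{sharp} holds and Theorem \ref{main} applies. The
same is true if $|a_1a_2|\le1$. We may therefore use the notation of this
section, with $\beta>1$ and $\mu\ge0$. Condition \eqref{sharp} reads
$\log\beta\le\mu$.

Let $\varphi=\log\varrho+a\theta$. This function is harmonic. Its derivative in
the direction of reflection is 0 on $D_2$ and $(b-a)/\varrho\ge0$ on $D_1$. So if
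$X(0)\ne0$, then until $X$ hits the origin, $\varphi(X)$ is a continuous local
martingale plus a non-decreasing process. Such a process cannot tend to
$-\infty$, so $X$ never hits the origin. Its successive tours therefore cover
$[0,\infty)$, and $X$ is a function of $X(0)$ and $W$. Only the starting point 0
remains to be considered.

\medskip
\emph{Part 1: uniqueness when $\log\beta\le\mu$.} Let $X$ and $Y$ be the
conditionally independent solutions from the origin given by (B). By (A), their
joint law is invariant under Brownian scaling. For $k\in\mathbb Z$ let $S_k$ be
the first time that $r=e^k$. If $Z(S_0)=0$ almost surely, the same is true at
each $S_k$. Then $Z$ vanishes after each $S_k$ by the previous paragraph, so
$Z\equiv0$ and we are done. Suppose instead that for some $\eps>0$ the events
\[A_k=\{\norm{Z(S_k)}>\eps e^k\},\]
which form a stationary sequence, have positive probability.

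For $m\ge1$ let $J_m=\inf\{k>m:A_k\text{ occurs}\}$. As in Kac's recurrence
theorem,
\[\sum_{n>m}\P(A_0,\,J_m>n)
=\sum_{n>m}\P(A_{-n}\cap A^c_{m+1-n}\cap\dots\cap A_0^c)\le m+1.\]
Indeed, if $j$ is the largest non-positive index for which $A_j$ occurs, the
$n$th event in the second sum requires $-j\le n\le m-j$. Thus
\begin{equation}\label{kac}
\E[J_m;A_0]<\infty\qquad\text{for every }m.
\end{equation}
We will contradict this.

For a tour started at $(0,1)$, let $\chi$ be the supremum of those $z\in[0,1]$
for which it is $z$-clean. Put $\Delta=\log\xi-\mu$ and
$\Theta=|\Delta|+\log(1/\chi)$. By Lemmas \ref{half} and \ref{clean}(i),
independent copies of $(\Delta,\Theta)$ satisfy the hypotheses of Lemma
\ref{walk}. Fix $v>0$ with $\E\nu=\infty$. Fix $\eps'\in(0,1)$ with
$\eps'\max(1,a,\beta)\le\eps(1\wedge a)$.

Let $T_0$ be the first time after $S_0$ at which $X$ and $Y$ are both on $D_1$,
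$r\ge1$, and $\norm Z\le\eps'e^{-v}r$. We claim that
$\P(T_0<\infty\mid\calF_{S_0})>0$. Restart at $S_0$ and let $N$ be large. With
positive probability, $W_1,W_2\ge-1$ on $[0,1]$, $W_2\ge N$ on $[1,2]$, and
$W_1(2)-W_1(1)<-r(1)$. On this event $\norm{Z(1)}\le C$ by Lemma \ref{apriori},
with $C$ independent of $N$. During $[1,2]$ we have $X_2,Y_2\ge N$, so only $D_1$
acts. At some time in this interval $X_1=Y_1=0$, and then
$\norm Z\le(1+b)C$. This proves the claim. Fix $m$ such that
$\Gamma=A_0\cap\{T_0<S_m\}$ has positive probability.

On $\Gamma$ put $H_0=r(T_0)$ and $z=\norm{Z(T_0)}$. Given $T_{n-1}$ and
$H_{n-1}$, run a tour from $(0,H_{n-1})$, driven by the increments of $W$ after
$T_{n-1}$. Let $T_n$ be the time at which it ends. Let
$\xi_n,\chi_n,\Delta_n,\Theta_n$ be the quantities defined above for this tour
after rescaling by $H_{n-1}$, and put
\[H_n=\xi_nH_{n-1}+\beta^nz.\]
Given $\Gamma$, the pairs $(\Delta_n,\Theta_n)$ are independent copies of
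$(\Delta,\Theta)$. Define $V_n$ and $\nu$ from them as in Lemma \ref{walk}. Then
\begin{equation}\label{height}
H_n\ge H_0\exp(V_n-v+n\mu).
\end{equation}

If $1\le n<\nu$, then $\chi_ne^{V_{n-1}}>1$. Since $e^\mu\ge\beta$,
\eqref{height} gives
\[\beta^{n-1}z\le\eps'\beta^{n-1}e^{-v}H_0\le\eps'\chi_nH_{n-1}.\]
So the $n$th tour is $\beta^{n-1}z$-clean. By Lemma \ref{clean}(ii) and
induction, for $n<\nu$ the $n$th tour is traced by one of $X$ and $Y$, and at
time $T_n$ the two solutions are on $D_1$ at heights $H_n$ and $H_n-\beta^nz$.
During this tour $r\ge(1\wedge a)\chi_nH_{n-1}$, so $\norm Z\le\eps r$ by the
choice of $\eps'$.

It follows that for $n<\nu$, the event $A_k$ fails whenever $k>m$ and
$e^k\le H_n$. By \eqref{height}, $\log H_n\ge n\mu-v$ for such $n$. Hence
$J_m\ge(\nu-1)\mu-v$ on $\Gamma$. Since $\mu\ge\log\beta>0$ and
$\E[\nu\mid\Gamma]=\infty$, this contradicts \eqref{kac}.

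\medskip
\emph{Part 2: non-uniqueness when $\log\beta>\mu$.} For $0<\eps<1/2$ consider the
pair with $X(0)=(0,2\eps)$ and $Y(0)=(0,\eps)$. Constants below do not depend on
$\eps$. The origin is never hit, so $\tau_n\to\infty$. Let $S$ and $S'$ be the
first times that $r=1$ and $r=2$, and let $N=\min\{n:\tau_n\ge S\}$. We will show
that, with probability at least $1/2$, $z_N$ is not small and $\tau_N$ is not
large.

Since $\E\log\xi<\log\beta$, we can choose a small $s>0$, and then $p\in(0,s)$,
with $\beta^{-p}\E\,\xi^s<1$. Put $\gamma=s-p$ and
$\Phi_n=\wh r_n^{\,s}z_n^{-p}$. There is $\lambda<1$ such that
\begin{equation}\label{drift}
\E[\Phi_{n+1}\mid\calF_{\tau_n}]\le\lambda\Phi_n+Cr_n^\gamma.
\end{equation}
Indeed, if $z_n/r_n$ is below a suitable constant, Lemma \ref{turn}(ii) bounds
the left side by $\lambda\Phi_n$. Otherwise it bounds it by
$C\Phi_n\le Cr_n^\gamma$.

Next we show that
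\begin{equation}\label{green}
\E\sum_{n<N}r_n^\gamma\le C.
\end{equation}
The function $h=e^{\gamma\varphi}$ is comparable to $\varrho^\gamma$. Its
Laplacian is $\gamma^2(1+a^2)h/\varrho^2$, and its derivatives in the directions
of reflection are non-negative. Since $r\ge\norm X$, It\^o's formula gives
\[\E\int_0^{S'}r(t)^{\gamma-2}\,dt\le\E\int_0^{S'}\norm{X(t)}^{\gamma-2}\,dt\le C.\]
By Lemma \ref{apriori}, with probability at least $c$ given $\calF_{\tau_n}$,
neither solution moves by more than $r_n/8$ during $[\tau_n,\tau_n+r_n^2]$. On
that event the turn is not completed in this interval. For if $z_n\ge r_n/2$,
then $Z_2$ does not vanish, and if $z_n<r_n/2$, then each solution avoids one of
the faces. If $n<N$, we also have $r\le9r_n/8<2$ on the interval. Thus
\[\E\Big[\int_{\tau_n}^{\tau_{n+1}\wedge S'}r(t)^{\gamma-2}\,dt\Bigm|
\calF_{\tau_n}\Big]\ge cr_n^\gamma\qquad\text{on }\{n<N\},\]
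and summing over $n$ proves \eqref{green}.

Multiply \eqref{drift} by $1_{\{n<N\}}$, take expectations, and sum over $n$.
Since $\Phi_0\le C$, \eqref{green} yields $\E\sum_{n<N}\Phi_n\le C$. Let
$r^*_{n+1}$ be the maximum of $r$ on $[\tau_n,\tau_{n+1}]$, so that $r_N^*\ge1$.
By Lemma \ref{turn}(i) and the Cauchy--Schwarz inequality,
\begin{gather*}
\E z_N^{-p}\le\E\sum_{n<N}(r^*_{n+1})^sz_{n+1}^{-p}
\le C\,\E\sum_{n<N}\Phi_n\le C,\\
\E\tau_N^{\gamma/2}\le\E\sum_{n<N}(\tau_{n+1}-\tau_n)^{\gamma/2}
\le C\,\E\sum_{n<N}r_n^\gamma\le C.
\end{gather*}
Hence there are $t_0,\delta>0$, independent of $\eps$, such that
\begin{equation}\label{apart}
\P\Big(\sup_{t\le t_0}\norm{Z(t)}\ge\delta\Big)\ge\tfrac12.
\end{equation}

By Lemma \ref{apriori}, the laws of $(W,X,M,Y,L)$ are tight for locally uniform
convergence. Take a weak limit along a sequence $\eps\to0$. The equation
$m=\calT m$ is preserved under locally uniform convergence of $f$ and $m$. The
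independence of the increments of $W$ from the joint past is preserved under weak
convergence. So the limit consists of two solutions started at the origin, with
the same filtration and Brownian motion. The event in \eqref{apart} is closed, so
\eqref{apart} holds in the limit. Thus pathwise uniqueness fails, and by (A)
there is no strong solution from the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nbhd}]
If $|a_1a_2|<1$, or if $a_1,a_2>0$, Theorem \ref{main}(i) applies in a
neighborhood. If $a_1,a_2<0$ and $a_1a_2=1$, then $R$ is not completely-$\calS$.
So let $(a_1,a_2)=(-a_0,b_0)$ with $a_0,b_0>0$ and $a_0b_0=1$. If $a_0<b_0$,
Theorem \ref{threshold} gives uniqueness in a neighborhood. If $a_0=b_0=1$, it
gives non-uniqueness for all $a=b>1$. It remains to treat $a_0>b_0$.

Let $(a,b)$ range over a small compact neighborhood of $(a_0,b_0)$, on which
$\mu<0$. We claim that there is $s>0$ such that, if $\beta$ is close enough to 1,
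\begin{equation}\label{super}
z_n^2\,\wh r_n^{\,s}\quad\text{is a supermartingale.}
\end{equation}
Consider one turn with $r(0)=1$, and write $\zeta=\wh r(\tau_*)/\wh r(0)$. By
\eqref{mellin} and Lemma \ref{turn}(ii) with $p=0$, there are $s_1,u>0$,
$\Lambda\ge1$ and $\lambda<1$, independent of $(a,b)$, such that
$\E\zeta^{s_1}\le C$ always and $\E\zeta^{s_1}\le\lambda$ if $z\le u$. By
Jensen's inequality, for $0<s\le s_1$,
\begin{equation}\label{near}
\E[(z'/z)^2\zeta^s]\le\beta^2\lambda^{s/s_1}\qquad\text{if }z\le u.
\end{equation}

Now let $z>u$. Suppose that $W$ stays within a small distance $\eta$ of the path
that moves linearly from 0 to $(-2,0)$ during $[0,1]$, and then to $(-2,-3-3b)$
during $[1,2]$. This has probability at least $q=q(\eta)>0$. By Lemma
\ref{apriori}, $L_2(1)\le\eta<u/(1+\beta)$, so $\sigma_*>1$ by \eqref{level}. Up
to time $\sigma_*\wedge2$, the process $X_1$ is the one-dimensional reflection of
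$X_1(0)+W_1$. Hence $M_1\le3$ there, and $X_1\le2\eta$ on $[1,\sigma_*\wedge2]$.
If $\sigma_*>2$, we would get $X_2(2)\le1+(-3-3b+\eta)+3b<0$. So $\sigma_*\le2$
and $w\le X_1(\sigma_*)\le2\eta$. For small $\eta$ this gives
$z'\le2b\eta\le\beta z/2$. Since $(\zeta^s-1)^+\le(s/s_1)\zeta^{s_1}$, we obtain
\begin{equation}\label{far}
\E[(z'/z)^2\zeta^s]\le\beta^2\big(1-\tfrac34q+Cs\big)\qquad\text{if }z>u.
\end{equation}
Fix $s$ with $Cs\le q/4$. For $\beta$ close to 1 the right sides of \eqref{near}
and \eqref{far} are at most 1, which proves \eqref{super}.

Let $X$ and $Y$ be two solutions with the same starting point. Fix $A>0$, let $S$
be the first time that $r\ge A$, and put $U(t)=\norm{Z(t\wedge S)}$. We check the
hypothesis of Lemma \ref{upcross} for a level $\ell>0$. Let $T$ be a stopping
time with $U(T)=\delta$; we may assume $T<S$. Let $T'$ be the first zero of $Z_1$
from time $T$ on. By Lemma \ref{quarter}, after exchanging $X$ and $Y$ if
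necessary, $\norm Z\le C\delta$ on $[T,T']$. So for small $\delta$, the process
$U$ can hit $\ell$ before 0 only if $T'<S$ and $Z(T')\ne0$.

In that case start a sequence of turns at $T'$. Their ends tend to infinity or to
a zero of $Z$, and $\norm Z\le Cz_n$ on $[\tau_n,\tau_{n+1}]$. So hitting $\ell$
before 0 requires $z_n\ge\ell/C$ for some $n$. Since $\wh r_n\ge z_n$,
\eqref{super} and the maximal inequality bound the conditional probability of
this by $C\delta^2A^s\ell^{-2-s}$. Lemma \ref{upcross} gives $U\equiv0$. Letting
$A\to\infty$ we get $X=Y$, and then $M=L$ because $R$ is invertible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} R.~F. Bass, Two results from Mandelbaum's paper: ``The dynamic
complementarity problem,'' arXiv:2407.00833.

\bibitem{BB1} R.~F. Bass and K. Burdzy, Uniqueness for the Skorokhod problem in
an orthant: critical cases, arXiv:2407.05140.

\bibitem{BB2} R.~F. Bass and K. Burdzy, Pathwise non-uniqueness for Brownian
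motion in a quadrant with oblique reflection, arXiv:2405.06144.

\bibitem{Bax} P.~H. Baxendale, Statistical equilibrium and two-point motion for a
stochastic flow of diffeomorphisms, in \emph{Spatial Stochastic Processes},
Birkh\"auser, 1991, 189--218.

\bibitem{BEK} A. Bernard and A. El Kharroubi, R\'egulations d\'eterministes et
stochastiques dans le premier ``orthant'' de $\R^n$, \emph{Stochastics
Stochastics Rep.} 34 (1991), 149--167.

\bibitem{CD} L. Chaumont and R.~A. Doney, Pathwise uniqueness for perturbed
versions of Brownian motion and reflected Brownian motion, \emph{Probab. Theory
Related Fields} 113 (1999), 519--534.

\bibitem{DI} P. Dupuis and H. Ishii, On Lipschitz continuity of the solution
mapping to the Skorokhod problem, with applications, \emph{Stochastics
Stochastics Rep.} 35 (1991), 31--62.

\bibitem{DR} P. Dupuis and K. Ramanan, Convex duality and the Skorokhod problem
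I, II, \emph{Probab. Theory Related Fields} 115 (1999), 153--195, 197--236.

\bibitem{HR} J.~M. Harrison and M.~I. Reiman, Reflected Brownian motion on an
orthant, \emph{Ann. Probab.} 9 (1981), 302--308.

\bibitem{HJ} R.~A. Horn and C.~R. Johnson, \emph{Matrix Analysis}, 2nd ed.,
Cambridge University Press, 2013.

\bibitem{KW} O. Kella and W. Whitt, Stability and structural properties of
stochastic storage networks, \emph{J. Appl. Probab.} 33 (1996), 1169--1180.

\bibitem{Ku} T.~G. Kurtz, Weak and strong solutions of general stochastic models,
\emph{Electron. Commun. Probab.} 19 (2014), no.~58.

\bibitem{Man} A. Mandelbaum, The dynamic complementarity problem, unpublished
manuscript.

\bibitem{Ta} H. Tanaka, Stochastic differential equations with reflecting
boundary condition in convex regions, \emph{Hiroshima Math. J.} 9 (1979),
163--177.

\bibitem{TW} L.~M. Taylor and R.~J. Williams, Existence and uniqueness of
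semimartingale reflecting Brownian motions in an orthant, \emph{Probab. Theory
Related Fields} 96 (1993), 283--317.

\bibitem{VW} S.~R.~S. Varadhan and R.~J. Williams, Brownian motion in a wedge
with oblique reflection, \emph{Comm. Pure Appl. Math.} 38 (1985), 405--443.

\bibitem{Wa} C. Wang, Perturbed Brownian motion reflected at a time-dependent
boundary, arXiv:2609.20491.

\bibitem{W95} R.~J. Williams, Semimartingale reflecting Brownian motions in the
orthant, in \emph{Stochastic Networks}, IMA Vol. Math. Appl. 71, Springer, 1995,
125--137.

\end{thebibliography}

\end{document}
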